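\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage{parskip}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fv}{\mathfrak v}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spn}{span}

\title{Singularities of energy minimizing maps in every stable homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}
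\subjclass[2020]{58E20; 53C43; 55Q45}
\keywords{minimizing tangent maps; harmonic maps between spheres; stable homotopy groups}

\begin{document}

\begin{abstract}
We study the topology of isolated singularities of energy minimizing maps into round spheres. For every $k\geq1$ we find an infinite arithmetic progression of dimensions $n$ such that each element of $\pi_{n+k}(S^n)$ is the class of a minimizing tangent map. In particular these groups are entirely represented by harmonic maps between round spheres, which answers a question of Yau for infinitely many groups in every positive stem. In high dimensions the problem is reduced to a finite system of equations for Hermite polynomials, and this system is solved with prescribed topological data.
\end{abstract}

\maketitle

\section{Introduction}
Let $B^N\subset\R^N$ be the unit ball and $S^n$ the round unit sphere. A map $u\in H^1(B^N,S^n)$ is \textit{energy minimizing} if no map with the same boundary values has smaller Dirichlet energy. If in addition $u$ is non-constant and homogeneous of degree zero, it is a \textit{minimizing tangent map}. When such a map is smooth away from the origin, it restricts to a harmonic map $S^{N-1}\to S^n$ and determines a class in $\pi_{N-1}(S^n)$.

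By the work of Schoen and Uhlenbeck \cite{SU}, minimizing tangent maps are the local models for the singularities of minimizers. It is a long-standing problem to find out which models exist, see the survey \cite{Hardt}. In low dimensions the answer is very restrictive. Brezis, Coron and Lieb \cite{BCL} proved that only the degrees $\pm1$ occur for maps $B^3\to S^2$, and Nakajima \cite{Nak} proved the same for $B^4\to S^3$. Recent classification results for complex projective targets are given in \cite{GGZ}. The basic homotopically non-trivial examples are $x/|x|$ \cite{JK,Lin} and the cones over the three Hopf maps \cite{CG}. We know of no earlier non-trivial example in a stable group $\pi_{n+k}(S^n)$ with $k\geq1$.

Our main result shows that there is no restriction on the stable class of a singularity.

\begin{theorem}\label{thm:min}
For every $k\geq1$ there is an infinite arithmetic progression of integers $n$ with the following property. Every element of $\pi_{n+k}(S^n)$ is the class of a minimizing tangent map $B^{n+k+1}\to S^n$ which is smooth away from the origin and is the only minimizer with its boundary values.
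\end{theorem}

A class of this kind must first of all contain a harmonic map between round spheres. Whether every class does is Problem 112 in Yau's list \cite{Yau}. The joins and Hopf constructions of Smith \cite{Smith}, see also \cite{ER}, represent several groups of low dimension. Gastel \cite{Gastel} treated $\pi_{n+1}(S^n)$ for $n\geq3$ and $\pi_{n+2}(S^n)$ for odd $n\geq5$. Very recently the problem was solved for $\pi_n(S^n)$ by Fu, Hong and Wang \cite{FHW} and by Zhang \cite{Zhang}, and for $\pi_3(S^2)$, see \cite{Xiong}. These constructions start from symmetric representatives of the classes in question. We deduce Theorem\,\ref{thm:min} from the following result, which applies to all positive stems.

\begin{theorem}\label{thm:harm}
Let $k\geq1$ and $c>0$. There is an infinite arithmetic progression of integers $n$ such that every map $S^{n+k}\to S^n$ is homotopic to a non-constant smooth harmonic map $u$ with $|\nabla u|\leq cn$.
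\end{theorem}

The progressions are not explicit, and we do not obtain all large $n$.

Our maps have the form $F/|F|$, where $F$ is close to a harmonic polynomial map and $\log|F|$ varies slowly. As the dimension grows, the obstruction to correcting such a map converges to a finite system of equations for Hermite polynomials. This rests on the classical Gaussian limit of spherical harmonics; see \cite{Davey} for related uses of high dimensions. The parameters of the system are ratios of dimensions. Orthogonal multiplications let us add any number of auxiliary unknowns without changing the stem. We use these unknowns to prescribe an eigenspace, in the spirit of the transversality method of Colin de Verdi\`ere \cite{CdV}. The topological input is the Kahn--Priddy theorem \cite{KP}; for its relation to even maps of spheres see \cite{MMN}.

\textbf{Organisation:}
Section\,\ref{sec:pre} collects preliminaries. In Section\,\ref{sec:sys} we introduce the limit system and state the existence result for it, Proposition\,\ref{prop:adm}. Section\,\ref{sec:pde} derives Theorems\,\ref{thm:min} and \ref{thm:harm} from this proposition. Its proof is finite-dimensional and occupies Section\,\ref{sec:con}.

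\section{Preliminaries}\label{sec:pre}
Throughout, $k\geq1$ is fixed and
$$m=2^{2k+4},\qquad p=m-k.$$
We will use that for $2^r\mid q$ there is an \textit{orthogonal multiplication} $\R^{r+1}\times\R^q\to\R^q$. This is a bilinear map with $|w\cdot y|=|w||y|$, and we take the last basis vector to act as the identity.

\subsection{A criterion for minimality}
The following argument goes back to J\"ager and Kaul \cite{JK}.

\begin{lemma}\label{lem:hardy}
Let $N\geq3$ and let $u:S^{N-1}\to S^n$ be harmonic with $|\nabla u|<(N-2)/2$. Then the homogeneous extension of $u$ to $B^N$ is the only energy minimizer with its boundary values.
\end{lemma}
\begin{proof}
Let $v$ be a competitor. Test $-\Delta u=|\nabla u|^2u$ with $v-u$ and use $2u\cdot(v-u)=-|v-u|^2$. This gives
$$\int|\nabla v|^2-\int|\nabla u|^2=\int|\nabla(v-u)|^2-\int|\nabla u|^2|v-u|^2.$$
By Hardy's inequality the right-hand side is positive unless $v=u$.
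\end{proof}

\subsection{Hermite and Laguerre polynomials}
We refer to \cite{Janson} for Mehler's formula and hypercontractivity. Let $\E$ be the standard Gaussian expectation in the variables $(x,\xi)\in\R^m\times\R^R$. We give $x$ weight one and $\xi$ weight two, and put
$$\cN=-\Delta_x+x\cdot\partial_x+2(-\Delta_\xi+\xi\cdot\partial_\xi),\qquad \fq(\varphi,\psi)=\E[\varphi\,\cN\psi]=\E[\nabla\varphi\cdot\nabla\psi],$$
where $\nabla=(\partial_x,\sqrt2\,\partial_\xi)$. Let $H_d=\ker(\cN-d)$, with the scalar product of $L^2$, and let $H^x_d$ consist of its elements which do not depend on $\xi$. The \textit{leading form} $\hat f$ of $f\in H_d$ is its part of weighted degree $d$. Integration by parts gives, for $f,g\in H_d$ and any polynomial $\rho$,
\begin{equation}\label{eq:parts}
2\,\E[g\,\nabla\rho\cdot\nabla f]=\fq(\rho,fg),\qquad \fq(f^2,f^2)=\tfrac{4d}3\,\E f^4.
\end{equation}

Let $h_d$ be the orthonormal Hermite polynomials and $h_\beta=\prod_ih_{\beta_i}(x_i)$. The number $\E[h_ah_bh_c]$ is positive if $a+b+c$ is even and $a,b,c$ satisfy the triangle inequalities, and it is zero otherwise. Moreover
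\begin{equation}\label{eq:four}
\E[h_d^2h_e^2]=\sum_i\binom di\binom ei\binom{2i}i.
\end{equation}
Since $3^{-d}2^i\binom di$ is a binomial distribution, $\E h_d^4$ equals $9^d$ up to a polynomially bounded factor. For the same reason $3^{-d-e}\,\E[h_d^2h_e^2]$ is exponentially small in $\Lambda$ if $d,e\lesssim\Lambda\lesssim|d-e|$.

Let $\ell_s\in H_{4s}$ be the unit vector whose leading form is a positive multiple of $|\xi|^{2s}$. It has non-negative coefficients in the Hermite basis. Hence $\E[\ell_a\ell_b\ell_c]\geq0$, with strict inequality if $a,b,c$ satisfy the triangle inequalities. The generating function of the Laguerre polynomials gives
$$\pi_t(s):=\E[\ell_s^2\ell_t]=C_t\sum_{i\leq t/2}\frac{s(s-1)\cdots(s-t+i+1)\,(s+R/2)_i}{4^i\,i!^2\,(t-2i)!},\qquad C_t>0,$$
where $(\cdot)_i$ is the rising factorial. Thus $\pi_t$ is a polynomial of degree $t$, non-decreasing on the integers $s\geq0$. It follows that
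$$Z_s:=\fq(\ell_s^2,\ell_s^2)=\sum_t4t\,\pi_t(s)^2$$
is increasing and grows faster than any power of $s$. By hypercontractivity it grows at most exponentially.

\section{The limit system}\label{sec:sys}
In this section we describe the equations which govern the limit of high dimensions. It is convenient to allow a general class of them.

\begin{defn}
A \textit{system} consists of finitely many Euclidean spaces $H_{(\iota)}$, ranks $r_\iota$, a symmetric bilinear form $\fq$ and a linear form $\fv$ on $\bigoplus\Sym^2H_{(\iota)}$. A \textit{solution} with parameters $c_\iota\in\R$ is a family of \textit{components} $(E_\iota,\Gamma_\iota)$, where $E_\iota\subset H_{(\iota)}$ is a subspace of dimension $r_\iota$ and $\Gamma_\iota\in\Sym^2E_\iota$, such that $\rho=\sum\Gamma_\iota$ satisfies
\begin{equation}\label{eq:system}
\langle Te,g\rangle:=\fq(\rho,eg)+\fv(eg)=c_\iota\langle e,g\rangle\qquad\text{for }e\in E_\iota,\ g\in H_{(\iota)}.
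\end{equation}
The first equality defines a symmetric operator $T$ on each space. There are as many equations as unknowns, and the solution is \textit{regular} if their linearization is invertible. It is \textit{positive} if all $\Gamma_\iota$ are positive definite.
\end{defn}

For a component of rank one we call $\Gamma_\iota$ its \textit{mass}. If a solution is positive, write $\Gamma_\iota=|f_\iota|^2$ with $f_\iota\in H_{(\iota)}^{r_\iota}$. Then $f$ is a critical point of
\begin{equation}\label{eq:functional}
\tfrac12\fq(\rho,\rho)+\fv(\rho)-\sum c_\iota\|f_\iota\|^2,
\end{equation}
and regularity means that $f$ is non-degenerate modulo $\prod O(r_\iota)$. Unless stated otherwise, the spaces consist of Hermite polynomials, $\fq$ is the form of Section\,\ref{sec:pre}, $\fv=0$, and $\rho$ is regarded as a polynomial.

\begin{remark}
These equations are invariant under $O(m)$. Our solutions which break this symmetry have $m$ components of rank one and positive mass, spanned by independent linear forms $u_1,\dots,u_m$. For the $i$-th of them we always replace $H_1$ by $\spn(x_1,\dots,x_i)$. This fixes a slice for $O(m)$ and loses no equation. Indeed, if $m_i$ are the masses, the invariance says that the matrix $\sum m_i\,(T-c_i)u_i\otimes u_i$ is symmetric. It is also strictly triangular, so it vanishes.
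\end{remark}

At a regular solution, adding $t\fq(\varphi,\cdot)$ to $\fv$ changes $\rho$ by $t\mathcal R\varphi+O(t^2)$. We put
$$\fq^\eff(\varphi,\psi)=\fq(\varphi+\mathcal R\varphi,\psi).$$
The difference $\fq^\eff-\fq$ involves only the pairings of $\varphi$ and $\psi$ with the products $eg$ in (\ref{eq:system}). If $\varphi\in\Sym^2E_\iota$, then $\mathcal R\varphi=-\varphi$.

\begin{lemma}\label{lem:add}
Let a regular solution be given. Enlarge the system by new spaces and parameters, and for each new index put $K_\iota=\ker(T-c_\iota)$.
\begin{enumerate}
\item If $r_\iota=\dim K_\iota$ and $\fq^\eff$ is non-degenerate on $\bigoplus\Sym^2K_\iota$, then adding the components $(K_\iota,0)$ gives a regular solution.
\item Let $\dot c$ be a variation of all parameters and $\dot\rho$ the induced variation of the given solution. Consider the \emph{reduced system} with spaces $K_\iota$, forms $\fq^\eff$ and $\fq(\dot\rho,\cdot)$, and parameters $\dot c_\iota$. Each of its regular solutions $(E_\iota,\Gamma_\iota)$ continues to solutions of the enlarged system with parameters $c+\eps\dot c$ and new components $(E_\iota+O(\eps),\eps\Gamma_\iota+O(\eps^2))$. They are analytic in $(\eps,\dot c)$ and regular for small $\eps\neq0$.
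\end{enumerate}
\end{lemma}
\begin{proof}
Solve the old equations for the old components by the implicit function theorem. Write each new $E_\iota$ as a graph over a subspace of $K_\iota$, and solve the equations with $g\perp K_\iota$ for the graph map. In case (1) the remaining equations have linearization $\fq^\eff$. In case (2) replace $\Gamma_\iota$ by $\eps\Gamma_\iota$ and divide the remaining equations by $\eps$. At $\eps=0$ they are those of the reduced system.
\end{proof}

We now specify the solutions that we need. Let $e_0,\dots,e_R$ be the standard basis of $\Z^{R+1}$.

\begin{defn}\label{def:adm}
Let $\sigma=(\sigma_0,\dots,\sigma_R)$ be a vector of positive integers with $\sigma_0=1$ and $D:=|\sigma|\geq4$, and let $\theta\in\R_{>0}^R$. Consider a system whose components are labelled by \textit{types} $\tau\in\Z_{\geq0}^{R+1}$, with spaces and parameters
$$H_{d_\tau},\quad d_\tau=D-|\tau|\geq1,\qquad c_\tau=\theta\cdot(\sigma-\tau):=\sum_{j=1}^R\theta_j(\sigma_j-\tau_j).$$
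We require that the types are $0$, with rank $p$, the vectors $e_0,\dots,e_R$, with ranks at most $2k+4$, and further types with $\tau_0=1$. A regular solution, with bases $f_\tau$ of the spaces $E_\tau$, is \textit{admissible} for $\alpha\in\pi_k^s$ if:
\begin{enumerate}[(i)]
\item $\Gamma_\tau$ is positive definite for $\tau\neq0$, while $\Gamma_0=0$ and $\theta\mapsto\Gamma_0$ is a submersion there;
\item $x\mapsto\hat f_0(x,0)$ maps $S^{m-1}$ to $\R^p\setminus\{0\}$ and represents $\pm\alpha$;
\item at each zero $(x,\xi)\neq0$ of $\hat f_0$, none of the vectors $\hat f_{e_0},\dots,\hat f_{e_R}$ vanishes.
\end{enumerate}
\end{defn}

The following statement is proved in Section\,\ref{sec:con}.

\begin{proposition}\label{prop:adm}
Every $\alpha\in\pi_k^s$ has an admissible solution.
\end{proposition}

\section{From the limit system to minimizing maps}\label{sec:pde}
In this section we fix an admissible solution and turn it into a harmonic map.

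\subsection{The setting}
By (i) there is an analytic curve $\theta(\eps)$ through $\theta$ along which $\Gamma_0=\eps^2\,\mathrm{Id}$. Along it we write
$$\rho=\eps^2|f_0|^2+\sum_{\tau\neq0}|f_\tau|^2,\qquad f=f^\eps,$$
where $f^\eps$ is analytic also at $\eps=0$. For large real $q$ put $\eta=q^{-1/2}$ and $\eps=q^{-a}$, with a small $a\in(0,1/(4D))$ to be chosen below. Choose multiples $q_1,\dots,q_R$ of $m$ and an integer $q_0$ with
\begin{equation}\label{eq:dims}
q_j=4\sigma_jq/\theta_j(\eps)+O(1),\qquad q_0\geq q^2.
\end{equation}
All constants in this section are independent of $q$ and $q_0$. For $X=(x,y_0,\dots,y_R)$ in $\R^N=\R^m\times\prod\R^{q_j}$ set
$$t_j=\frac{|y_j|^2}{q_j},\qquad \xi_j=\sqrt{\frac{q_j}2}\,(t_j-t_0),\qquad \varrho=\frac{t_0+\dots+t_R}{R+1}+\eta|x|^2,\qquad \omega^2=\varrho+|x|^2+|\xi|.$$
Then $\varrho\leq\omega^2\lesssim\varrho/\eta$. The norms $\|\cdot\|_2$ and $\|\cdot\|_{H^1}$ refer to the standard Gaussian measure on $\R^N$. For this measure the moments of $(x,\xi)$ are those of $\E$ up to $O(\eta)$.

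We treat $\sigma$ as one more type, of rank one and with $d_\sigma=0$. Let $\Phi_\tau$ be the tensor product of the traceless parts of the $y_j^{\otimes\tau_j}$, normalized by $|\Phi_\tau|^2=\prod t_j^{\tau_j}$. A \textit{map of type} $\tau$ has the form $v=\check v\otimes\Phi_\tau$, with $\check v$ an $\R^{r_\tau}$-valued function of $x,t_0,\dots,t_R$. These are exactly the $\prod O(q_j)$-equivariant maps with the given target. On $\check v$ the Laplacian and the heat semigroup act as those of the space in which each $q_j$ is replaced by $q_j+2\tau_j$.

Let $\partial_j=\partial/\partial t_j$. In the variables $x,\xi$ and $t=t_0$ we have, on polynomials of bounded degree,
\begin{equation}\label{eq:tilde}
\Delta_x+\sum_{j=0}^R\frac{4t_j\partial_j^2+2(q_j+2\tau_j-2\sigma_j)\partial_j}{q_j}=\Delta_x+2t\Delta_\xi+2\partial_t+O(\eta).
\end{equation}
Give $t$ weight two. The limit operator maps the forms of weighted degree $d$ onto those of degree $d-2$, and setting $t=1$ identifies its kernel with $H_d$. So $f_\tau\in H_{d_\tau}^{r_\tau}$ determines linearly a form $\tilde f_\tau$ in the kernel of (\ref{eq:tilde}), whose coefficients are within $O(\eta)$ of those of the homogenized $f_\tau$. Omitting $\sigma_j$ in (\ref{eq:tilde}), we identify in the same way $H_{d_\tau}^{r_\tau}$ with the space $\mathcal P_\tau$ of harmonic polynomial maps of type $\tau$ and degree $D$.

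For maps $v,g$ of type $\tau$ which are homogeneous of degrees $D$ and $D-2$, put $d=d_\tau$, $e=\max(d-1,0)$ and
$$\|v\|=\sup_{\varrho=1}\big(\omega^{-d}|v|+\omega^{-e}|dv|\big),\qquad \|g\|_*=\sup_{\varrho=1}\omega^{-e}|g|.$$
Here $|dv|$ is the \textit{operator} norm. On $\{\varrho=1\}$ we have $|d\Phi_\tau|\lesssim\eta$ and $|d\xi|\lesssim1$. Hence $\|\tilde f_\tau\Phi_\tau\|\lesssim1$ for bounded $f_\tau$, and $\|\cdot\|\lesssim\|\cdot\|_2$ on $\mathcal P_\tau$.

\subsection{Two estimates}

\begin{lemma}\label{lem:linear}
Let $g$ be continuous and orthogonal to $\mathcal P_\tau$. Then there is a unique $v\perp\mathcal P_\tau$ of type $\tau$ and degree $D$ with $\Delta v=g$, and
$$\|v\|_{H^1}\lesssim\|g\|_2,\qquad \|v\|\lesssim(\log q)\,\|g\|_*.$$
\end{lemma}
\begin{proof}
For a spherical harmonic $Y$ of degree $i$ we have $\Delta(|X|^DY)=(D-i)(D+i+N-2)|X|^{D-2}Y$. This gives existence, uniqueness and $\|v\|_2\lesssim\|g\|_2$. The $H^1$-bound follows from $\|\nabla v\|_2^2=D\|v\|_2^2-\langle v,g\rangle$.

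Assume $\|g\|_*=1$, so that $\|v\|_2\lesssim1$. Fix $X$ with $\varrho(X)=1$ and write $\omega=\omega(X)$. Let $X_s$ be Brownian motion started at $X$, with semigroup $P_s$. For $S=C_0\omega^2$, with $C_0$ a large constant, we use
$$v=P_Sv-\frac12\int_0^SP_sg\,ds.$$
In every fixed $L^b$-norm, and also in the dimensions $q_j+2\tau_j$, the moments of the $\chi^2$-distribution give
$$\omega(X_s)^2\lesssim\omega^2+s,\qquad \varrho(X_s)^{\pm1}\lesssim(1+s)^{\pm1},\qquad t_j(X_s)^{-1}\lesssim s^{-1}.$$
Recall also that $|dP_sg|\leq s^{-1/2}(P_s|g|^2)^{1/2}$ in any dimension. For $s\leq1$ we obtain $|P_sg|+s^{1/2}|dP_sg|\lesssim\omega^e$. For $1\leq s\leq S$ we apply the same facts to $\check g$, which satisfies $|\check g|\leq\omega^e\varrho^{(D-2-e)/2}\prod t_j^{-\tau_j/2}$. Since $|d\Phi_\tau|\lesssim S^{-1/2}$, this yields
$$|P_sg|+s^{1/2}|dP_sg|\lesssim\omega^es^{(d-2-e)/2}.$$
So the integral contributes $O(\log q)$ to $\|v\|$.

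It remains to treat $P_S\check v$. Put $q_j'=q_j+2\tau_j$ and $Y=X_S/\sqrt{S+t_0}$, in the dimensions $q'_j$. We claim that the law of $Y$, averaged over $\prod O(q_j')$, has a density with respect to the Gaussian measure which is bounded in $L^4$. This is clear for the variable $x$. For the $j$-th block Mehler's formula gives the density
$$\sum_ib^iL_i(z)L_i,\qquad b=\frac{t_0}{S+t_0},\quad z=\frac{|y_j|^2/t_0-q_j'}{\sqrt{2q_j'}},$$
where the $L_i$ are the orthonormal polynomials of the standardized $\chi^2$-distribution; the case $t_0=0$ follows by continuity. Their three-term recurrence implies $|L_i(z)|\leq(|z|+3)^i$, and hypercontractivity gives $\|L_i\|_4\leq3^i$. As $b(|z|+3)\lesssim1/C_0$, the claim follows. By homogeneity and H\"older's inequality, $\check v(X_S)$ has $L^{3/2}$-norm $O(S^{d/2})$. Therefore $|P_S\check v|+S^{1/2}|dP_S\check v|\lesssim\omega^d$.
\end{proof}

Let $f$ be close to $f^\eps$ and let $v=(v_\tau)$ belong to the convex set
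$$\mathcal K=\{v\in C^1\ :\ \|v_\sigma\|\leq\eta,\ \|v_\tau\|\leq\sqrt\eps\text{ for }\tau\neq\sigma\}.$$
Put $\tilde f_\sigma=1$ and $u_\tau=\tilde f_\tau\Phi_\tau+v_\tau$, and define
$$F=\big(u_\sigma,\ \eta\eps\,u_0,\ (\eta\,u_\tau)_{\tau\neq0,\sigma}\big).$$

\begin{lemma}\label{lem:F}
On $\{\varrho=1\}$ we have $|F|\gtrsim1$ and $|dF|/|F|\lesssim\min(\eps,\eta\omega^{D-1})$.
\end{lemma}
\begin{proof}
Clearly $|dF|\lesssim\eta\eps\omega^{D-1}+\eta\omega^{D-2}$. If $\omega\leq\eta^{-1/3}$, all $t_j$ are close to $1$ and $|F|\geq|u_\sigma|\gtrsim1$. Since $\eps\geq\eta^{1/(2D)}$ and $D\geq4$, it suffices to show
$$|F|\gtrsim\eta\omega^{D-1}\qquad\text{for }\omega\geq\eta^{-1/(2D)}.$$
In this range $\tilde f_\tau=\hat f_\tau(x,\xi)+o(\omega^{d_\tau})$. If $(x/\omega,\xi/\omega^2)$ lies outside a fixed small neighbourhood of the zeros of $\hat f_0$, then $|F|\gtrsim\eta\eps\omega^D\geq\eta\omega^{D-1}$. Inside this neighbourhood (ii) gives $|x|^2\lesssim|\xi|\lesssim\max t_j/\eta$, so that $t_j\gtrsim1$ for some $j$. For this $j$, condition (iii) gives $|u_{e_j}|\gtrsim\omega^{D-1}$.
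\end{proof}

\subsection{The nonlinear equation}

\begin{proposition}\label{prop:pde}
For large $q$ there are $f$ and $v\in\mathcal K$ such that $U=F/|F|$ is harmonic.
\end{proposition}
\begin{proof}
Let $\mathfrak g$ be the Lie algebra of $O(m)\times\prod O(r_\tau)$. This group acts on $f$ and on $F$, and $f^\eps$ has finite stabilizer. We restrict $f$ to a slice through $f^\eps$ and solve
\begin{equation}\label{eq:pde}
\Delta F=2\nabla\log|F|\cdot\nabla F+\eta^2\varrho^{-1}(\kappa+\Omega)F
\end{equation}
with additional unknowns $\kappa\in\R$ and $\Omega\in\mathfrak g$. A solution is smooth away from the origin, and the tension field of $U$ on $S^{N-1}$ is $\eta^2\varrho^{-1}\Omega U$. By invariance of the energy the tension field is $L^2$-orthogonal to $\Omega U$. Hence it vanishes.

Let $z=(f,\kappa,\Omega)$ be bounded, and put
$$g_\tau=2\nabla\log|F|\cdot\nabla u_\tau+\eta^2\varrho^{-1}(\kappa+\Omega)u_\tau-\Delta(\tilde f_\tau\Phi_\tau).$$
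By (\ref{eq:tilde}) the last term is $\sum_j(4\sigma_j/q_j)(\partial_j\tilde f_\tau)\Phi_\tau$. Lemma\,\ref{lem:F} gives $\|g_\sigma\|_*\lesssim\eps\eta$, and for $\tau\neq\sigma$ it gives $\|g_\tau\|_*\lesssim\eps$ and $\|g_\tau\|_2\lesssim\eta$. Define $h_\tau\in\mathcal P_\tau$ by $g_\tau-h_\tau/\varrho\perp\mathcal P_\tau$. Since $\omega\lesssim\eta^{-1/2}$ on $\{\varrho=1\}$, the map $h_\tau/\varrho$ obeys the same bound in $\|\cdot\|_*$ as $g_\tau$. Let $v'_\tau$ solve $\Delta v'_\tau=g_\tau-h_\tau/\varrho$. By Lemma\,\ref{lem:linear} and elliptic regularity, $(z,v)\mapsto v'$ is a compact continuous map into $\mathcal K$. Equation (\ref{eq:pde}) holds if $v'=v$ and $h=0$.

Suppose $v'=v$. Consider the set where $\omega\leq\eta^{-b}$ and $|t_0-1|\leq\eta$, with $b>0$ small. Its complement contributes less than any power of $\eta$ to the norms below. On this set, write $|v|_1=|v|+|dv|$ and let $O'$ denote a bound up to a factor $\eta^{-Cb}$. Then
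$$\nabla\log|F|=\nabla\log|\Phi_\sigma|+\tfrac12\eta^2\nabla\rho+O'(\eta^3+|v_\sigma|_1+\eta^2|v|_1).$$
Moreover $2\nabla\log|\Phi_\sigma|\cdot\nabla(\tilde f_\tau\Phi_\tau)=\Delta(\tilde f_\tau\Phi_\tau)+\sum_j\frac{2\sigma_j\tau_j}{q_jt_j}\tilde f_\tau\Phi_\tau$. With (\ref{eq:dims}) and $\theta=\theta(\eps)$ we get
\begin{align*}
g_\sigma&=\eta^2(\kappa+\tfrac12\theta\cdot\sigma)\Phi_\sigma+O'(\eta^3+\eta|v_\sigma|_1),\\
g_\tau&=\eta^2\big(\nabla\rho\cdot\nabla f_\tau+(\kappa+\tfrac12\theta\cdot\tau+\Omega)f_\tau\big)\Phi_\tau+O'(\eta^3+|v_\sigma|_1+\eta|v|_1).
\end{align*}
The main term of $g_\sigma$ is removed by $h_\sigma/\varrho$, up to the stated error. So Lemma\,\ref{lem:linear} gives first $\|v_\sigma\|_{H^1}=O'(\eta^3)$ and then $\|v\|_{H^1}\lesssim\eta^2$. By (\ref{eq:parts}) we conclude that
$$\eta^{-2}h=\Psi(z)+O(\eta^{1/2}),\qquad \Psi_\sigma=\kappa+\tfrac12\theta\cdot\sigma,\qquad \Psi_\tau=\tfrac12(T-c_\tau)f_\tau+(\Psi_\sigma+\Omega)f_\tau.$$

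The polynomial map $\Psi$ vanishes at $z^\eps=(f^\eps,-\frac12\theta\cdot\sigma,0)$. For $\eps>0$ its derivative $\Psi'$ at $z^\eps$ is invertible. Indeed, by regularity the Hessian of (\ref{eq:functional}) maps the slice onto a complement of $\mathfrak gf^\eps$. By analyticity in $\eps$ we have $|\Psi'^{-1}|\lesssim\eps^{-C}$ for some $C$. Choose $a$ so small that $\eta^{1/2}\leq\eps^{2C+2}$, and let $\mathrm{pr}$ be the retraction onto the ball of radius $\eps^{C+1}$ about $z^\eps$. By Schauder's theorem
$$(z,v)\longmapsto\big(\mathrm{pr}(z-\Psi'^{-1}\eta^{-2}h),\,v'\big)$$
has a fixed point. There the argument of $\mathrm{pr}$ is $z^\eps+O(\eps^{C+2})$. It lies inside the ball, and so $h=0$.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem\,\ref{thm:harm}]
Let $\alpha\in\pi^s_k$ and take $F$ from Propositions\,\ref{prop:adm} and \ref{prop:pde}. Collecting all types with $\tau_0=1$, we can write
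$$F=(F_0,\ w_0\otimes y_0,\ \dots,\ w_R\otimes y_R).$$
For $j\geq1$ the vector $w_j$ has at most $2k+4$ entries. The number $r$ of entries of $w_0$ does not depend on $q_0$, and we take $q_0$ divisible by $2^r$. Orthogonal multiplications in which the last basis vector is left unused turn $F$ into
$$G=(F_0,\ w_0\cdot y_0,\ \dots,\ w_R\cdot y_R):\R^N\setminus\{0\}\to\R^{N-k}.$$
This is a constant linear image of $F$ with $|G|=|F|$. Hence $u=G/|G|$ satisfies $\Delta u=-|\nabla U|^2u$. So $u$ is a non-constant harmonic map $S^{n+k}\to S^n$, where $n=N-k-1$, and $|\nabla u|=|\nabla U|$. Since $|X|^2\lesssim N\varrho$, Lemma\,\ref{lem:F} gives on the unit sphere
$$|\nabla u|^2\leq N\,|dF|^2/|F|^2\lesssim N\eps^2/\varrho\lesssim\eps^2N^2.$$
For large $q$ this is the required bound.

To find the class of $u$, first deform $v$ linearly to $0$; by Lemma\,\ref{lem:F} no zeros appear. Next add the unused basis vector to each $w_j$, which can only increase $|G|$. Then deform the old $w_j$ to $0$, and $F_0(x,y)$ to $F_0(x,0)$. The result is $(F_0(x,0),y)$, which is homotopic to a suspension of $\hat f_0(\cdot,0)$. After a reflection of the target if necessary, $u$ represents $\alpha$.

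By varying $q$ in (\ref{eq:dims}) we can make $q_1+\dots+q_R$ equal to any large multiple of $m$. As $\pi_k^s$ is finite, we can use the same sum for all $\alpha$. Then every large multiple $q_0$ of a fixed power of two serves all $\alpha$ at once. For these dimensions $\pi_{n+k}(S^n)=\pi_k^s$.
\end{proof}

\begin{proof}[Proof of Theorem\,\ref{thm:min}]
Apply Theorem\,\ref{thm:harm} with $c=1/4$, and then Lemma\,\ref{lem:hardy}.
\end{proof}

\section{Existence of admissible solutions}\label{sec:con}
In this section we prove Proposition\,\ref{prop:adm}. The solution is a perturbation of a single component $\R\ell_1$, and to leading order its other components have the form $\ell_s(\xi)w(x)$. We call $s$ the \textit{level}. The components of level $0$ make certain prescribed polynomials $w$ eigenvectors of $T$. Copies of these eigenvectors at a level $M$ create a potential for the components of types $0,e_0,\dots,e_R$, which lie at levels near $L\gg M$. This potential determines the homotopy class.

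\subsection{A polynomial representative}
Write $x=(\zeta,x')$ with $\zeta=(x_1,\dots,x_{p-1})$ and $x'=(x_p,\dots,x_m)$. Let $A=\{1,\dots,k+3\}$ and $x^\flat=(x_i)_{i\notin A}$. Fix disjoint sets $I,I'\subset\{k+4,\dots,p-1\}$ with $k+1$ elements each, and put $b(x)=|x_I|^2|x_{I'}|^2$. Let $\mathfrak r\subset\R^p$ be the non-positive half of the $(p-1)$-st axis.

\begin{lemma}\label{lem:top}
There are an even number $K_0\geq6$, a homogeneous polynomial map $P^0:\R^m\to\R^p$ of degree $K_0$, a closed cone $\mathcal C$ on which $|x|\lesssim|x'|$, and a closed cone $\mathcal C^\flat$ in the variables $x^\flat$ on which $|x^\flat|\lesssim\min(|x'|,|x_I|,|x_{I'}|)$, such that:
\begin{enumerate}[(a)]
\item $P^0$ has no zero in $\mathcal C\setminus\{0\}$, and $P^0_{p-1}\gtrsim|x'|^{K_0}+b(x)|x|^{K_0-4}$ outside the interior of $\mathcal C$. Every map $S^{m-1}\to\R^p\setminus\{0\}$ which equals $P^0$ on $\mathcal C$ and avoids $\mathfrak r$ elsewhere represents $\pm\alpha$.
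\item $P^0_a$ depends only on $x^\flat$ for $a\in A\cup\{p\}$, and $-P^0_2\gtrsim|x'|^{K_0}$ for $x^\flat\notin\mathcal C^\flat$.
\item $P^0_a=b\,Q_a+\epsilon_a|x'|^{K_0}$ with polynomials $Q_a$, where $\epsilon_a=0$ unless $a\in\{2,p-1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Kahn--Priddy theorem \cite{KP}, in the geometric form of \cite{LR}, says that for $k\geq1$ every $2$-primary element of $\pi^s_k$ is represented by a double cover of a closed framed $k$-manifold, with the induced framing. Trivial covers represent all multiples of $2$. So $\alpha$ is represented by such a cover $\tilde Y\to Y$, with $Y$ non-empty. Embed $Y$ in the projective space of $\{x_A=0\}$ by a classifying map. Then $\tilde Y\subset S^{m-1}$, and in general position it misses $\{x'=0\}$ and $\{b=0\}$.

Choose an odd map $\tilde Y\to S^{k+1}$. Orthogonal multiplication turns it into an odd and null-homotopic map $\tilde Y\to SO(m)$. This trivializes $T\R P^{m-1}\oplus\R$ over $Y$. The framing of $Y$ now gives a framing of its normal bundle, whose lift to $\tilde Y$ represents $\pm\alpha$. Number the $p-1$ coordinates of this framing by $a\in\{1,\dots,p\}\setminus\{p-1\}$. The directions $\partial_i$, $i\in A$, span a subbundle of rank $k+3$. As $p\geq3k+8$, we can deform the framing so that the coordinates with $a\in A\cup\{p\}$ vanish on this subbundle.

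Take even functions $\psi_a$ which vanish on $\tilde Y$ and have these coordinates as differentials. For $a\in A\cup\{p\}$ take them to be functions of $x^\flat/|x^\flat|$. Arrange that $\psi_2<0$ outside the interior of a thin cone $\mathcal C^\flat$ about $\tilde Y$. Let $\mathcal C$ be the cone over a thin tubular neighbourhood of $\tilde Y$, and let $\psi_{p-1}$ be even, negative on $\tilde Y$ and positive outside the interior of $\mathcal C$. Approximate the $\psi_a$ uniformly, on the respective unit spheres, by forms $Q_a$ of a common even degree. Finally take $\epsilon_2<0<\epsilon_{p-1}$ small. The last assertion of (a) is the Pontryagin--Thom construction.
\end{proof}

\subsection{Initial choices}
Fix a multiple $K$ of $4$ which is large compared with $K_0$. We write $[i]$ for the exponent vector of $x_i$ and put
$$\lambda_a=K[a]\quad(a<p),\qquad \lambda_p=(K-3)[1]+3[p].$$
For $p\leq l\leq m$ let $l^*=l-p+3\in A$. We use the following \textit{pairs} $g=(\beta,\beta')$ of exponents of equal degree, each with a \textit{pivot} $i$ for which $\beta_i>\beta_i'$:
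\begin{enumerate}[I.]
\item $(\lambda_a,\beta')$, where $x^{\beta'}$ occurs in $\varpi P^0_a$ and $\varpi=\sum_{l\geq p}x_l^{K-K_0}$. The pivot is $a$ if $a<p$, and $1$ if $a=p$.
\item $((K-1)[l^*],(K-1)[l])$ for $l\geq p$, with pivot $l^*$.
\item $(\lambda_a,\lambda_{a'})$ for $a<a'\leq p$, with pivot $a$.
\end{enumerate}
Pairs with the same pivot $i$ have distinct vectors $(\beta'-\beta)/(\beta_i-\beta_i')$. Indeed, a monomial of $\varpi bQ_a$ has an exponent between $1$ and $K_0$ in a variable of $I\cup I'$ other than the pivot. As $K$ is large, the corresponding entry determines $\beta_i-\beta_i'$. The other cases are immediate from (c).

Fix $R=6r+2\geq2m^2$ with $r\equiv1\bmod4$. Define \textit{offsets} $o_0=o_1=0$ and $o_j=j$ for $2\leq j\leq R$. Choose positive rational numbers $\bar\sigma_1,\dots,\bar\sigma_R$ with
\begin{equation}\label{eq:moments}
\sum\bar\sigma_j=4,\qquad\sum\bar\sigma_jo_j=\tfrac12,\qquad\sum\bar\sigma_jo_j^2=\tfrac32.
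\end{equation}
They are obtained by perturbing the weights $\frac{61}{16},\frac18,\frac1{16}$ at the offsets $0,2,4$. Consider the spaces
\begin{align*}
E^0_0&=\spn\{h_{\lambda_a}:a\leq p\},& E^0_{e_0}&=\spn\{h_{K-1}(x_l):l\geq p\},\\
E^0_{e_1}&=\spn\{h_{K-1}(x_a):a\in A\},& E^0_{e_j}&=\spn\{h_{K-1+4j}(x_i):i\in A\text{ or }i\geq p\}\quad(j\geq2).
\end{align*}
A polynomial is called \textit{separable} if it is a sum of even polynomials in single variables $x_i$.

\begin{lemma}\label{lem:V0}
For every large $K_1$ there is a combination $V_0$ of all $h_j(x_i)^2$, $1\leq j\leq K_1$, with positive coefficients and the following property. The spaces $E^0_0,E^0_{e_0}$ and $E^0_{e_j}$, $j\geq1$, are full eigenspaces of the form $\E[V_0\,eg]$ on the respective $H^x_d$. Their eigenvalues are $c,c$ and $c-\vartheta_j$, where $\vartheta_1>0$ and $\bar\sigma\cdot\vartheta<0$.
\end{lemma}
\begin{proof}
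For separable $V_0$ each $h_\beta$ is an eigenvector, with eigenvalue $\E V_0+\sum_iv_i(\beta_i)$. Here $v_i$ lies in the cone spanned by the sequences $d\mapsto\E[h_j^2h_d^2]-1$. By (\ref{eq:four}), the truncation of this cone to $1\leq d\leq d_0$ has interior points and contains the sequence $d\mapsto d$. Letting $j\to\infty$ shows that its closure contains the last basis vector. So the last entry of an interior point may be increased at will, and every interior point extends to the next truncation.

For all $a<p$ take the same interior point $v_a=v$ on $\{1,\dots,K\}$, very close to $d\mapsto d$. For $l\geq p$ start from the multiple of $v$ with $v_l(3)=v(K)-v(K-3)$, and raise $v_l(K-1)$ to $v(K)$. Extend all sequences so that they have common and very large values at the points $K-1+4j$, $2\leq j\leq R$. The listed vectors then have the required eigenvalues. All values of the $v_i$ not involved in these conditions are free, and so are $c$, the $\vartheta_j$ and $v_p(3)$. For a generic choice no further $h_\beta$ joins the eigenspaces.
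\end{proof}

We fix such a $K_1$, larger than $K+4R$ and than twice the number of pairs plus two.

\subsection{The components of level zero}
For a pair $g=(\beta,\beta')$ with pivot $i$ and an integer $\mu_g\geq0$, put $h_g=h_{\beta+\mu_g[i]}$ and $h'_g=h_{\beta'+\mu_g[i]}$.

\begin{proposition}\label{prop:low}
For arbitrarily large $\Lambda$ there are integers $\mu_g$ and $J$ with the following property. Let $t_g$ be any non-zero numbers. Then a system with spaces $H_d^x$, $d<2J$, and ranks one has positive regular solutions with rational parameters, such that each of
$$h_j(x_i)\quad(1\leq j\leq K_1),\qquad h_g+t_gh_g',\qquad t_gh_g-h_g',\qquad h_{2J}(x_i)$$
is arbitrarily close to an eigenvector of $T$ with simple eigenvalue. The components are spanned by the eigenvectors of the first two kinds. The linear ones have masses $\asymp1$, the others of the first kind have masses $O(1/\Lambda)$, and those of the second kind have arbitrarily small masses.
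\end{proposition}
\begin{proof}
\textit{Separable solutions.} Choose rationally independent numbers $\nu_1<\dots<\nu_{p-1}$ in $(1,2)$ and $\nu_p,\dots,\nu_m$ in $(2K,3K)$. Then $\nu\cdot(\beta'-\beta)>0$ for every pair. The components $\R x_i$ with masses $\nu_i/4$ form a regular solution with $Th_\beta=(\nu\cdot\beta)h_\beta$. Add the components $\R h_j(x_i)$, $2\leq j\leq K_1$, with mass zero. On the span of their squares, $\fq^\eff$ is $\fq$ applied to the Hermite terms of degree greater than two, and so it is positive definite. By Lemma\,\ref{lem:add} the solution stays regular. All nearby masses $m_{ij}$, on the same lines, therefore give regular solutions with uniformly bounded $\mathcal R$. For them
$$Th_\beta=\sum_iv_i(\beta_i)\,h_\beta,\qquad v_i(d)=\sum_jm_{ij}\,\fq(h_j^2,h_d^2).$$
Here $\fq(h_j^2,h_d^2)$ is a polynomial of degree $j$ in $d$, which vanishes at $0$ and has positive leading coefficient. So the values of $v_i$ at any $K_1$ positive integers are independent linear functions of the masses.

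\textit{Resonances.} Take $m_{ij}=b_{ij}\Lambda^{1-j}$, with $b_{ij}>0$ such that
$$v_i(\Lambda\chi)/\Lambda\longrightarrow\varphi_i(\chi)=\nu_i\chi+\chi^2+\dots+\chi^{K_1}.$$
For a pair with pivot $i$ define $\chi_g>0$ by $(\beta_i-\beta_i')(\varphi_i'(\chi_g)-\nu_i)=\nu\cdot(\beta'-\beta)$, and let $\mu_g=\lfloor\Lambda\chi_g\rfloor$. Pairs with the same pivot have distinct $\chi_g$. The conditions that $h_g$ and $h_g'$ have equal eigenvalues are linear in the $b_{ij}$. In the limit $\Lambda\to\infty$ they hold and are independent. So for large $\Lambda$ they hold after a small change of the $b_{ij}$, which we take generic subject to them.

The eigenspace of $h_g$ is then $\spn(h_g,h_g')$, and the $h_{2J}(x_i)$ have simple eigenvalues, where $2J$ exceeds all degrees used so far. To see this, encode a monomial by the formal sum of its symbols (variable, positive exponent). An identical coincidence of two eigenvalues makes the difference of two such sums a combination of the differences belonging to the pairs. Each pair has two symbols which occur in no other pair, and they enter with opposite signs. This leaves only the coincidence of $h_g$ with $h_g'$.

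\textit{The reduced system.} We apply Lemma\,\ref{lem:add}\,(2) to new components spanned by $w_g=z_gh_g+z_g'h_g'$. The reduced functional is
$$\tfrac12\fq^\eff\Big(\sum w_g^2,\sum w_g^2\Big)-\sum(a_gz_g^2+a_g'z_g'^2).$$
By the independence just noted, $\dot c$ can produce any $a_g,a_g'$. So each $(z,z')$ with non-zero entries is critical for a unique $(a,a')$. It is non-degenerate if the rational map $(z,z')\mapsto(a,a')$ has non-zero Jacobian there. We show that this Jacobian does not vanish identically.

Rescale $h_g$ and $h_g'$ so that $\fq(h^2,h^2)=1$ for both, and let $\Lambda\to\infty$ along a subsequence. The difference $\fq^\eff-\fq$ involves only Hermite terms of degree at most $2K_1$. Before rescaling these are polynomially bounded in $\Lambda$, so they disappear in the limit. By the remarks after (\ref{eq:four}) and the Cauchy--Schwarz inequality, so do the terms which couple different pairs. By (\ref{eq:parts}) the quartic form tends to a multiple of a sum of binary forms
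$$z^4+6Cz^2z'^2+z'^4+\text{terms odd in }z,\qquad C=\lim\frac{\E[h_g^2h_g'^2]}{(\E h_g^4\;\E h_g'^4)^{1/2}}.$$
The Jacobian of such a form vanishes identically only if it is a function of $z^2\pm z'^2$, which forces $C=1/3$. But the quotient defining $C$ is a product over the variables of factors at most $1$. In some variable the two exponents are $0$ and at least $2$, or $3$ and at least $K-K_0$. By (\ref{eq:four}) that factor is at most $15^{-1/2}<1/3$.

Fix a large $\Lambda$ from the subsequence. The off-diagonal entry $\fq^\eff(\sum w^2,h_gh_g')$ is also a non-zero polynomial in $(z,z')$, because $\fq(h_gh_g',h_gh_g')\geq\E h_{\mu_g}^4$ is exponentially large. Take a generic $(z,z')$ with $z_g'/z_g$ close to $t_g$. Lemma\,\ref{lem:add} gives a positive regular solution in which each double eigenvalue has split, with eigenvectors close to $w_g$ and to its orthogonal complement in the plane. Finally perturb the parameters to rational values.
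\end{proof}

We fix $\Lambda$, large in terms of the previous choices, and with it the $\mu_g$ and $J$. Let $\mathcal W$ be the list consisting of $1$ and the polynomials of Proposition\,\ref{prop:low}, where $t_gh_g-h_g'$ is included only for pairs of kind III. Comparing leading forms shows that the squares of its elements are linearly independent.

\subsection{The top system}
Let $L$ run through the multiples of $J$ for which $L\bar\sigma$ is integral. As $Z_L$ is increasing and at most exponential, $Z_L\lesssim Z_{L-R}$ on a subset of positive density. Call a level $s$ \textit{resonant} if
\begin{equation}\label{eq:res}
l(l+6r)=12si+3i^2+6ri
\end{equation}
for some integers $l\geq0$ and $1\leq i\leq J$. The resonant levels have density zero. So we can fix a sequence $L\to\infty$ in the above subset such that no $L-o_j$ is resonant, and such that the limits
$$k^1_{ij}=\lim\frac1{Z_L}\sum_t4t\,\pi_t(L-i)\pi_t(L-j),\qquad k^0_{ij}=\lim\frac1{Z_L}\sum_t\pi_t(L-i)\pi_t(L-j)$$
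exist for $0\leq i,j\leq R$. Both matrices are positive semi-definite, and $k^1$ has positive diagonal.

The \textit{top system} with potential $V$ has the components $0,e_0,\dots,e_R$, with offsets $0,o_0,\dots,o_R$. Its spaces, ranks and parameters are those of Lemma\,\ref{lem:V0}. Its linear form is $\E[V\,\cdot\,]$, and its bilinear form between offsets $i$ and $j$ is $\E[\varphi\,(k^1_{ij}+k^0_{ij}\cN)\psi]$. The products of two basis vectors of one $E^0_\tau$, taken over all $\tau$, have distinct leading monomials. So this form is positive definite on $\bigoplus\Sym^2E^0_\tau$. Hence $(E^0_\tau,0)$ is a regular solution for $V=V_0$, and it continues analytically to nearby $V$.

Let $\delta>0$ be small, $u=\delta^{K_0}$ and $x^\delta=(\zeta/\delta,x')$. The constants in the next two statements do not depend on $\delta$.

\begin{proposition}\label{prop:topsys}
There are non-zero $t_g$ and a potential $V=\sum_{w\in\mathcal W\setminus\{1\}}m_ww^2=V_0+O(u^4)$, with all $m_w>0$, for which $\Gamma_0=0$ and $\Gamma_{e_j}=u^{11}(\mathrm{Id}+O(u))$. The map $(m_w)\mapsto\Gamma_0$ is a submersion there. The spaces $E_\tau$ are within $O(u^4)$ of $E_\tau^0$. Moreover $E_0,E_{e_0},E_{e_1}$ have bases whose leading forms $P,W_0,W_1$ satisfy on $S^{m-1}$:
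\begin{enumerate}
\item $P_a=x^{\lambda_a}+O(u^4)$ for all $a$.
\item $P_a=x_a^K+u^9\varpi P^0_a(x^\delta)+O(u^{10})$ for $a\in\{2,p-1\}$.
\item $P=u^9\varpi P^0(x^\delta)+O(u^9\delta)$ where $|\zeta|\lesssim\delta$.
\item $W_0=(x_l^{K-1})_{l\geq p}+O(u^4)$, and its first entry is $C u^9x_3^{K-1}+O(|x_p|^{K-13}+u^{10})$ with $C\neq0$.
\item $W_1$ has the entries $x_2^{K-1}+O(u^{10})$ and $x_{l^*}^{K-1}+C_lu^9x_l^{K-1}+O(u^{10})$ for $l\geq p$, with $C_l\neq0$.
\end{enumerate}
\end{proposition}
\begin{proof}
We give the polynomials $h_g+t_gh_g'$ of kinds I and II the coefficient $u^4$, and we will have $t_g=O(u^4)$. First add only the terms $u^4h_g^2$ to $V_0$. Their sum is separable, apart from a polynomial in $x_1^2,x_p^2$ of degree six in $x_p$. It does not couple different basis vectors of any $E^0_\tau$. So a separable correction of size $O(u^4)$ restores all the eigenvalues, and then $\Gamma=0$. Only the basis vectors involving $x_1$ or $x_p$ have changed. Modulo $O(u^{12})$ they have changed by monomials in $x_1,x_p$ whose exponents differ from the original ones by at most $12$.

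Next add the cross terms $2u^4t_gh_gh_g'$ and the terms $u^4t_g^2h_g'^2$. Modulo $O(u^{12})$, their effect is the first-order effect of the cross terms at $V_0$. We read it off from the triangle inequalities for Hermite products, using (b) and (c) of Lemma\,\ref{lem:top}:
\begin{itemize}
\item No cross term pairs non-trivially with $\Sym^2E^0_\tau$. Hence $\Gamma=O(u^{12})$.
\item The pair $(\lambda_a,\beta')$ adds a non-zero constant times $u^4t_gx^{\beta'}$ to $P_a$. Further terms in $P$ arise only if $a\in\{1,p\}$. They lie in $P_1$ and $P_p$, are divisible by $x_1$, and have the exponents of $\beta'$ in all variables other than $x_1,x_p$.
\item Pairs of kind I do not act on $h_{K-1}(x_p)$, or on $h_{K-1}(x_a)$ with $a\in A\setminus\{1\}$.
\item A pair of kind II couples $h_{K-1}(x_{l^*})$ with $h_{K-1}(x_l)$, and adds a multiple of $x_{l^*}x_l^{K-1}$ to $P_{l^*}$.
\end{itemize}
For kind I choose $t_g$ so that the main terms sum to $u^9\varpi P^0_a(x^\delta)$. The coefficients of this polynomial are $O(u^8)$, so $t_g=O(u^4)$. For kind II take $t_g=u^5$. Then (1)--(5) hold, and they survive changes of $V$ of size $O(u^{10})$.

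It remains to adjust $\Gamma$. For kind III fix a small $t_g<0$. The squares of the two polynomials belonging to $(\lambda_a,\lambda_{a'})$ then pair with $h_{\lambda_a}h_{\lambda_{a'}}$ with opposite signs. The only other off-diagonal pairing is with $h_{\lambda_1}h_{\lambda_a}$, when $a'=p$ and $a>1$. Separable potentials give arbitrary diagonal pairings. None of these potentials pairs with an off-diagonal product in some $\Sym^2E^0_{e_j}$, and those products are orthogonal to all others for the bilinear form of the top system.

Consider the cone of separable potentials plus positive combinations of the squares of kind III. By the previous paragraph, the derivative of $\Gamma$ at $V_0$ maps this cone onto the space of all $\Gamma$ with diagonal $\Gamma_{e_j}$. Add $u^{10}$ times an element of the cone with derivative zero, and add $u^{12}\sum h_{2J}(x_i)^2$. Still $\Gamma=O(u^{12})$. By the implicit function theorem, a correction of size $O(u^{11})$ makes $\Gamma_0$ zero and all diagonal entries of the $\Gamma_{e_j}$ equal to $u^{11}$. Their off-diagonal entries remain $O(u^{12})$.
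\end{proof}

\begin{lemma}\label{lem:fibre}
For small $\delta$, properties (1)--(5) imply that $P$ has no zero on $S^{m-1}$ and represents $\pm\alpha$. Suppose further that $\gamma\in\R^p\setminus\{0\}$ satisfies
\begin{equation}\label{eq:gamma}
\gamma_a\gtrsim|\gamma|\quad(a\in A),\qquad|\gamma_p|\lesssim u|\gamma|.
\end{equation}
If $x\in S^{m-1}$ and $P(x)\in\R_{>0}\gamma$, then $W_0(x)\neq0$, $W_1(x)\neq0$ and $|x_A|+|x'|\gtrsim1$.
\end{lemma}
\begin{proof}
Where $x^\delta\in\mathcal C$, property (3) applies. Outside the interior of this set $P$ avoids $\mathfrak r$, by (1) if $|x'|\leq1/2$, and by (2) and Lemma\,\ref{lem:top}\,(a) otherwise. This proves the first claim.

Let $P(x)\in\R_{>0}\gamma$. If $|x'|\leq1/2$, then (1) gives $|x_a|\gtrsim1$ for $a\in A$ and $|x_p|^3\lesssim u$, so the claims follow from (4) and (5). If $|x'|\geq1/2$, only $W_1(x)\neq0$ needs proof. Suppose $W_1(x)=0$. Then $|x_2|^{K-1}\lesssim u^{10}$ and $|x_A|^{K-1}\gtrsim u^9$, so that $|x_A|/\delta\to\infty$. Since $P_2(x)>0$, property (2) and Lemma\,\ref{lem:top}\,(b) force $(x^\delta)^\flat\in\mathcal C^\flat$. Hence $P_2(x)\lesssim u^9$. On the other hand $x^\delta\notin\mathcal C$, and Lemma\,\ref{lem:top}\,(a) gives $P_{p-1}(x)/u^9\to\infty$. This contradicts $\gamma_2\gtrsim|\gamma|$.
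\end{proof}

We fix a small $\delta$. All approximations below are taken so close that the estimates of Proposition\,\ref{prop:topsys} persist. In particular we fix a solution as in Proposition\,\ref{prop:low} for the chosen $t_g$, and replace the elements of $\mathcal W$ by the corresponding unit eigenvectors, rescaling the $m_w$ accordingly.

\subsection{Assembling the solution}
\textit{The first component.} Take $E=\R\ell_1\subset H_4$. Consider a Hermite polynomial in $\xi$ of degree $d'$ and of spherical degree $l$, multiplied by any Hermite polynomial in $x$. Up to a positive factor, $\cN\ell_1^2$ is the Wick polynomial of $|\xi|^4+2|\xi|^2$. Writing it in creation and annihilation operators shows that, for a suitable mass, $T$ acts on this product by
\begin{equation}\label{eq:T0}
\tfrac1{12}\big(3d'^2+6rd'-l(l+6r)\big).
\end{equation}
At level $s$ this equals $\fe(s):=s(s+r)$. By (\ref{eq:parts}), the Hessian of (\ref{eq:functional}) in a unit direction $g\perp\ell_1$ of the above product form is a positive multiple of $3\,\E[\ell_1^2g^2]-\E\ell_1^4$. This is $-12/R$, $0$ and $24/R$ for $d'=0,1,2$. So the solution is regular among $O(R)$-invariant polynomials. We work with these until the last step.

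A component of level $s$ and $x$-degree $d$ has the space $H_{4s+d}$ and a parameter $\fe(s)+\eps\dot c$. We keep the parameter of the first component fixed. In Lemma\,\ref{lem:add}\,(2) the kernels are $\ell_sH^x_d$. The reduced form between levels $s$ and $s'$ is
\begin{equation}\label{eq:reduced}
\sum_t\pi_t(s)\pi_t(s')\,\E[\varphi\,(4t+\cN)\psi],
\end{equation}
up to a correction which involves only the terms $t=1,2$ of $\ell_s^2$ and $\ell_{s'}^2$.

\textit{Levels $0$ and $M$.} At level $0$ we take the solution fixed above. At a large non-resonant level $M\geq J$ we add a \textit{copy} $\R\ell_Mw$ of each $w\in\mathcal W$, with mass zero and with $\dot c$ equal to the eigenvalue of $w$. Let $\mathcal G$ be the matrix of the effective form on the squares of the copies. All corrections concern the terms $t\leq2$ of (\ref{eq:reduced}). The $w^2$ are independent and $\pi_3(M)/\pi_2(M)\to\infty$, so $\mathcal G$ is positive definite for large $M$. The solution is therefore regular, and raising the parameters of the copies by a small vector $y$ produces the masses $\mathcal G^{-1}y+O(|y|^2)$. The column of $\mathcal G$ belonging to $w=1$ is a multiple of $(1,\dots,1)$. We also take $M$ so large that $(1+\cN/8M)V$ is very close to $V$.

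\textit{The types.} Put
$$Y=-\frac{\bar\sigma\cdot\vartheta}{M-1}>0,\qquad\vartheta'_j=\vartheta_j+2MYo_j.$$
By (\ref{eq:moments}) we have $\bar\sigma\cdot\vartheta'=Y$. The vectors $b_0=(1)_j$, $b_1=(o_j)_j$ and $b_2=\big(\binom{o_j}2\big)_j$ are part of a basis of $\Z^R$. After a small change of $\vartheta$, which we compensate by the $m_w$ so that $\Gamma_0=0$ persists, we can complete them to a basis $b_0,\dots,b_{R-1}$ with $\vartheta'\in\R b_3$.

Put $D=4L+K$. Let $(\sigma_1,\dots,\sigma_R)=L\bar\sigma+\sigma'$, where $\sigma'$ is a fixed integer vector whose products with $b_0,b_1,b_2$ are $K-1$, $\frac{r+3}4$ and $\frac{(r-1)(r+3)}8$. Set
$$\theta=\theta^0+\eps\theta^1,\qquad\theta^0_j=\fe(L)-\fe(L-o_j),\qquad\theta^1=L\vartheta'+\sum_{i\geq4}y_ib_i,$$
with bounded real $y_i$. From (\ref{eq:moments}) we get $|\sigma|=D$ and $\theta^0\cdot\sigma=\fe(L)$. So the types $0$ and $e_j$ have the levels $L$ and $L-o_j$, and their $x$-degrees are those of the top system. For large $L$ and small $\eps>0$ all $\theta_j$ are positive, because $\vartheta_1>0$.

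For each of the other components, say of level $s$ and total degree $d$, choose $z\in\Z^R$ independent of $L$ with
$$z\cdot b_0=d,\qquad z\cdot b_1=0,\qquad z\cdot b_2=-\fe(s)/2,\qquad z\cdot b_3=0.$$
Give it the type $\tau=\sigma-(0,z)$, which has non-negative entries for large $L$. Then $d_\tau=d$ and $c_\tau=\fe(s)+\eps\sum y_i\,z\cdot b_i$. The integers $z\cdot b_i$, $i\geq4$, are at our disposal. So we can let the vector of the $\dot c$ of these components range over any given rational subspace of dimension at most $R-4$. We take the span of the following vectors:
\begin{itemize}
\item the vector formed by the parameters at level $0$ and the rational eigenvalues of the copies;
\item the coordinate vectors of the remaining copies, of which there are at most $m+\binom p2$;
\item the vector $(1,\dots,1)$ on the copies;
\item rational approximations to the images under $\mathcal G$ of $(m_w)$ and of $\binom{p+1}2$ variations of $(m_w)$ along which $\Gamma_0$ is submersive.
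\end{itemize}
These are at most $p^2+m+3\leq R-4$ vectors, and all vanish on the first component.

\textit{The limit $L\to\infty$.} Let $N_L=8M\pi_{2M}(M)\pi_{2M}(L)\asymp L^{2M}$. Choose $\dot c$ in the above subspace so that, to first order, the copies have the masses $Lm_w/N_L$. Here $m_w$ is near its former value for $w\neq1$, and $m_1=LY+O(1)$. Write the $\Gamma_\tau$ of the top components as $L\bar\Gamma_\tau/Z_L$, and divide their equations by $L$.

Since $Z_L$ grows faster than any power, the top components have a negligible effect on the levels $0$ and $M$. In the top equations, level $0$ contributes $O(1/L)$. By (\ref{eq:reduced}), the copies with $w\neq1$ contribute the potential $(1+\cN/8M)\sum m_ww^2+o(1)$. The copy of $1$ contributes at level $L-o$ the scalar $m_1B(L-o)/N_L$, where $B$ is a polynomial of degree $2M$ with $B(L)/N_L\to1$. This scalar is
$$m_1B(L)/N_L-2MYo+o(1).$$
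The rescaled parameter of the types $0$ and $e_0$ is $\theta^1\cdot\sigma/L=LY+O(1)$. We choose $m_1$ so that it exceeds $m_1B(L)/N_L$ by $c+o(1)$. Then the net parameter of $e_j$ tends to $c-\vartheta_j'+2MYo_j=c-\vartheta_j$.

Thus the rescaled equations converge in $C^1$ to a triangular system, whose diagonal blocks are the regular lower system and the top system. For large $L$ the reduced system therefore has a regular solution as close to that of Proposition\,\ref{prop:topsys} as required. By the submersion property we can arrange $\Gamma_0=0$, and all other $\Gamma_\tau$ are positive. Lemma\,\ref{lem:add} and the implicit function theorem now give solutions, analytic in $\eps$, which satisfy (i) of Definition\,\ref{def:adm} for small $\eps>0$.

\textit{Regularity.} It remains to check the directions which are not $O(R)$-invariant. By (\ref{eq:res}) and (\ref{eq:T0}), at $\eps=0$ the operator $T-c_\tau$ is invertible on them for every component but the first, and its inverse has norm at most $12$. For the first component the Hessian has the kernel spanned by the $\xi_jg$, $g\in H_2^x$. After elimination of all other variables, the linearization on this kernel is $\eps\mathfrak b+O(\eps^2)$. Here $\mathfrak b$ is a sum of terms, each linear in one $\Gamma_\tau$ of the reduced solution.

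The linear components of level $0$ have no non-invariant directions, and they contribute the positive definite form $\fq(\sum m_{i1}x_i^2,g^2)$. The other components of level $0$ contribute $O(1/\Lambda)$, with a constant depending only on $K_1$ and $R$, plus an arbitrarily small term. The copies contribute $O(L^2/N_L)$. The top components contribute a power of $L$ divided by $Z_L$, since multiplication by a fixed polynomial has polynomially bounded norm on $H_d$, $d\leq D$. So $\mathfrak b$ is positive definite for our choice of $\Lambda$ and large $L$. We fix such an $L$. The solution is then regular for small $\eps>0$.

\subsection{The leading forms}
We finish by verifying (ii) and (iii) of Definition\,\ref{def:adm} for small $\eps$.

\begin{proof}[Proof of Proposition\,\ref{prop:adm}]
Expand $\rho=\sum\eps^i\rho^{(i)}$. For a component of level $s$ and $x$-degree $d$ expand a basis as $f=\sum\eps^if^{(i)}$, with $f^{(0)}\in\ell_sH_d^x$. The part of $f^{(i)}$ at a level $s'\neq s$ is obtained from the lower orders by (\ref{eq:system}), with the denominator $\fe(s)-\fe(s')$.

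\textit{Near $\xi=0$.} The copies of the $h_{2J}(x_i)$ have $x$-degree $2J$, and all other components have smaller $x$-degree. Let $\Pi(x)$ be the sum of the squares of the leading forms of these $m$ polynomials in $x$, weighted by the reduced masses of their copies. It is positive for $x\neq0$. Induction on $i$ shows that $\rho^{(i)}$ has degree at most $4Ji$ in $x$, and $f^{(i)}$ has degree at most $d+4Ji$. For $i\geq1$ the parts of exactly these degrees are
$$\sum_{j+j'=i-1}a_j(M)a_{j'}(M)\,\ell_{M-Jj}\,\ell_{M-Jj'}\;\Pi^i\qquad\text{and}\qquad a_i(s)\,\ell_{s-Ji}\,\Pi^i\,w,$$
where $w$ is the leading form of $f^{(0)}/\ell_s$, $a_0=1$, and terms with a negative index are zero. In this induction the denominators are positive and all Laguerre triple products are non-negative. As $\ell_M^2$ contains $\ell_J$, we get $a_i(s)>0$ whenever $Ji\leq s$. Hence
$$\hat f_0=\sum_{i=0}^{L/J}a_i'\,\eps^i|\xi|^{2(L-Ji)}\,\Pi^iP+\dots,\qquad a_i'>0,$$
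where the omitted terms contain a factor $\eps^i|\xi|^{2t}$ with $t+Ji>L$. For $|x|=1$ and $\eps+|\xi|\to0$, the vector $\hat f_0$ is therefore a positive multiple of $P(x)+o(1)$. By Lemma\,\ref{lem:fibre} this proves (ii).

At $\eps=0$ we have $\hat f_0=a_0'|\xi|^{2L}P$. Together with the above, this shows that the zeros of $\hat f_0$, normalized by $|\xi|=1$, satisfy $x\to0$ as $\eps\to0$.

\textit{Near $x=0$.} For $|\xi|=1$ we have
$$\hat f_0=a_0'P(x)-\eps\gamma+O(\eps|x|+\eps^2),$$
where $\gamma$ is a positive multiple of $\fq(\rho^{(1)},f_0^{(0)}\ell_{L+K/4})$. The first component and level $0$ do not contribute to $\gamma$. Each other level $s$ contributes $\ell_s^2\rho_s(x)$ to $\rho^{(1)}$. Up to an additive constant and a positive factor, $\rho_s$ is within $O(u)$ of $V_0$, or of $\sum h_d(x_i)^2$ summed over $i\in A$ and $i\geq p$, with $d\geq K-1$. Its contribution to $\gamma$ is a non-negative multiple of $\E[\rho_sf_0^{(0)}/\ell_L]$, and the multiple is positive for $s=L$. Each of these vectors satisfies (\ref{eq:gamma}), with constants independent of $\delta$. Hence so does $\gamma$. At the zeros of $\hat f_0$ we thus have $|x|^K\asymp\eps$, and $x/|x|$ accumulates only at points to which Lemma\,\ref{lem:fibre} applies.

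The $x$-degrees occurring in $\hat f_{e_j}$ are congruent to $3$ modulo $4$. For $j=0,1$ the map $\hat f_{e_j}$ is a positive multiple of $W_j(x)+O(\eps|x|^3)$. At the zeros of $\hat f_0$ we have $|W_j(x)|\gtrsim|x|^{K-1}$, which dominates the error. For $j\geq2$ the unperturbed term has degree at least $K+7$, so at these zeros
$$\hat f_{e_j}=-\eps\,C_j(x)+o(\eps|x|^3)$$
with a cubic form $C_j$. We compute $C_j$ level by level, as we did $\gamma$. The contribution of a level either vanishes for reasons of degree, or is a positive multiple of $(b_ix_i^3)_i+O(u|x|^3)$, where $b_i\asymp1$ and $i$ runs through $A$ and $\{p,\dots,m\}$. The level $L-j$ is of the second kind. By Lemma\,\ref{lem:fibre} we have $|x_A|+|x'|\gtrsim|x|$, so $|C_j(x)|/|x|^3$ is bounded away from zero. Thus no $\hat f_{e_j}$ vanishes at a zero of $\hat f_0$ when $\eps$ is small. This is (iii).
\end{proof}

\end{document}
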